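\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question*}{Question}
\newtheorem*{BL}{Weak Bombieri--Lang Conjecture}
\newtheorem*{FM}{Fontaine--Mazur Conjecture in weight one}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\newtheorem*{CA}{Corollary A}
\newtheorem*{CB}{Corollary B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\Ql}{\bar{\mathbb{Q}}_{\ell}}
\newcommand{\mc}{\mathcal}
\newcommand{\sesi}{\mathrm{ss}}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}

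\title{On the relative Fontaine--Mazur conjecture in weight one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider an $\ell$-adic local system, of any rank, on a normal variety over a finitely generated field of characteristic $0$. Assuming the weak Bombieri--Lang conjecture, we show that it is the Tate module of an abelian scheme as soon as each closed fiber is the Tate module of an abelian variety. An unconditional result on companions lets us pass to direct summands of Tate modules. Under the same assumption, the relative Fontaine--Mazur conjecture for local systems of weight one with Frobenius polynomials over a number field is thereby reduced to the case of Galois representations of number fields.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The relative Fontaine--Mazur conjecture}

Fontaine and Mazur \cite{FM} conjectured that an irreducible $\ell$-adic representation of the Galois group of a number field occurs, up to Tate twist, in the cohomology of a variety if it is unramified almost everywhere and de Rham above $\ell$. For a local system on a geometrically connected variety over a number field, Liu and Zhu \cite{LZ} showed that these two conditions propagate from one closed fiber to all the others. They conjectured that the local system then comes from a family of varieties. This is the \emph{relative Fontaine--Mazur conjecture}.

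The original conjecture attaches a variety to each closed point, but does not say that these varieties fit into a family. There are only countably many closed points, so the usual arguments with very general points give nothing. We study this gap for abelian varieties.

\begin{question*}
Suppose that every closed fiber of an $\ell$-adic local system is the Tate module of an abelian variety. Is the local system the Tate module of an abelian scheme?
\end{question*}

\subsection{Known results}

Snowden and Tsimerman \cite{ST} constructed families of elliptic curves from local systems of rank $2$ on curves with cyclotomic determinant, rational Frobenius traces and infinite monodromy at some puncture. Krishnamoorthy, Yang and Zuo \cite{KYZ} extended this to traces in a number field. Both proofs start from Drinfeld's work on $\GL_2$ over function fields, which produces abelian schemes modulo primes. We know of no such input in arbitrary rank.

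Shimizu \cite{Shi} showed how compatible systems over number fields yield compatible systems on arithmetic schemes. Over a number field, Patrikis, Voloch and Zarhin \cite{PVZ} characterized the systems of Tate modules of abelian varieties, assuming the Fontaine--Mazur, Grothendieck--Serre, Hodge and Tate conjectures.

The closest precedent is in anabelian geometry. Assuming the weak Bombieri--Lang conjecture, Bresciani \cite{BreA} proved a Hilbert irreducibility theorem for morphisms with fibers of positive dimension. In \cite{BreB} he used it to reduce the section conjecture over finitely generated fields to number fields.

\subsection{Local systems of abelian origin}

We call a $\Q_\ell$-local system on $S$ a \emph{Tate module} if it is isomorphic to $V_\ell A$ for an abelian scheme $A$ over $S$. A $\Ql$-local system is \emph{of abelian origin} if it is a direct summand of some $V_\ell A\otimes\Ql$. Its \emph{size} is the least relative dimension of such an $A$. Taking $S$ to be the spectrum of a field, these terms apply to Galois representations.

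\subsection{New, conditional result}

We use the following form of the conjecture of Bombieri and Lang.

\begin{BL}
Over a field finitely generated over $\Q$, no geometrically integral variety of general type and positive dimension has a Zariski dense set of rational points.
\end{BL}

A preprint on the conjectures of Vojta and Bombieri--Lang was circulated by OpenAI in December 2026 \cite{OAI}. We have not examined it, and we keep the conjecture as an explicit hypothesis.

\begin{TA}
Assume the weak Bombieri--Lang conjecture. Let $S$ be a normal, geometrically connected variety over a field $k$ finitely generated over $\Q$, and $L$ a semisimple $\Q_\ell$-local system on $S$. If $L_s^{\sesi}$ is a Tate module for every closed point $s$, then $L$ is a Tate module.

If $S$ is open in $\P^1$, the hypothesis is only needed for $s\in S(k)$.
\end{TA}

There is no condition on the rank, on the monodromy or on degenerations. The abelian varieties at different points need not be related in any way, and nothing is assumed about their polarizations or heights. If the fibers $L_s$ are themselves Tate modules, then $L$ is automatically semisimple by Lemma \ref{full}. So Theorem A gives a conditional affirmative answer to the question above.

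\subsection{New, unconditional result}

The Fontaine--Mazur conjecture produces summands of Tate modules rather than Tate modules. The next theorem bridges the difference.

Let $S$ be smooth and geometrically connected over a number field $k$. By a \emph{model} of $S$ we mean a smooth, quasi-projective $\mc O_k[1/N]$-scheme $\mc S$ with generic fiber $S$, where $\ell\mid N$. If $L$ extends to $\mc S$, its \emph{Frobenius polynomials} are the characteristic polynomials of the Frobenius elements at the closed points of $\mc S$.

\begin{TB}
Let $S$ be a smooth, geometrically connected variety over a number field, and $L$ a semisimple $\Ql$-local system on $S$ such that $L_s^{\sesi}$ is of abelian origin for every closed point $s$. Then $L$ extends to a model of $S$, and the following are equivalent.
\begin{enumerate}
\item The sizes of the $L_s^{\sesi}$ are bounded.
\item The coefficients of the Frobenius polynomials generate a number field.
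\item $L$ is a direct summand of $M\otimes\Ql$, where $M$ is a semisimple $\Q_\ell$-local system such that $M_s^{\sesi}$ is a Tate module for every closed point $s$.
\end{enumerate}
\end{TB}

\subsection{Consequences}

The two theorems together give a pointwise criterion for abelian origin.

\begin{CA}
Assume the weak Bombieri--Lang conjecture. A $\Ql$-local system on a smooth, geometrically connected variety over a number field is of abelian origin if and only if its closed fibers are of abelian origin and of bounded size.
\end{CA}

In weight one, the Fontaine--Mazur conjecture is expected to take the following form; compare \cite{PVZ}.

\begin{FM}
Let $W$ be a semisimple $\Ql$-representation of the Galois group of a number field. Suppose that $W$ is de Rham with Hodge--Tate weights in $\{0,1\}$ at every place above $\ell$. Suppose that at almost every place $v$ it is unramified, and its Frobenius eigenvalues are algebraic with all complex absolute values equal to $(Nv)^{1/2}$. Then $W$ is of abelian origin.
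\end{FM}

\begin{CB}
Assume the weak Bombieri--Lang conjecture, and the Fontaine--Mazur conjecture in weight one over all number fields. Let $S$ be a smooth, geometrically connected variety over a number field, and $L$ a semisimple $\Ql$-local system on a model of $S$. Suppose that
\begin{itemize}
\item the Frobenius polynomials have coefficients in a fixed number field, and their roots at a closed point $x$ have all complex absolute values equal to $|k(x)|^{1/2}$;
\item for one closed point $s\in S$, the fiber $L_s$ is de Rham with Hodge--Tate weights in $\{0,1\}$ at every place above $\ell$.
\end{itemize}
Then $L|_S$ is of abelian origin.
\end{CB}

Every local system of abelian origin satisfies these hypotheses on a suitable model.

\subsection{Discussion of contents}

Theorem A and its corollaries are conditional. Also, the relative Fontaine--Mazur conjecture predicts that the equivalent conditions of Theorem B always hold, and we do not prove this.

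The plan of the proof of Theorem A, namely Hilbert irreducibility at each finite level followed by induction on the transcendence degree, is that of \cite{BreB}. Moduli spaces twisted by a Galois representation appear in \cite{PVZ}. What we add is a reduction of the problem to such moduli spaces which requires no control on polarizations and tolerates non-semisimple fibers, and the descent back to the given local system. The use of Drinfeld's gluing theorem in Theorem B follows \cite{Shi}. There, the new points are the bound on the coefficient field and the construction of $M$.

\subsection{Conventions}

Varieties are quasi-projective. Local systems are lisse sheaves, identified with continuous representations of the arithmetic fundamental group. Semisimplicity refers to this representation, and $(-)^{\sesi}$ is the semisimplification. We write $G_F$ for the absolute Galois group of $F$. Frobenius elements are arithmetic, and $\Q_\ell(1)$ has Hodge--Tate weight $1$.

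By \emph{Faltings' theorem} we mean that, for abelian varieties $A,B$ over a field $F$ finitely generated over $\Q$, the representation $V_\ell A$ is semisimple and
\[\operatorname{Hom}(A,B)\otimes\Q_\ell=\operatorname{Hom}_{G_F}(V_\ell A,V_\ell B),\]
see \cite[Chapter VI]{FW}. In particular, $V_\ell A$ determines $A$ up to isogeny. Endomorphisms are taken over the base field, and $\End^0=\End\otimes\Q$.

\section{Spreading out local systems}

The results of this section are standard. We include proofs in order to have them in the required form.

\subsection{Full points}

Let $S$ be a normal, geometrically connected variety over a field $k$ finitely generated over $\Q$. Let $L$ be a local system on $S$, and $\Gamma$ the image of its monodromy representation.

\begin{definition}
Let $h/k$ be finite. A point $s\in S(h)$ is \emph{full} for $L$ if $G_h\to\pi_1(S)\to\Gamma$ is surjective.
\end{definition}

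At a full point, $L_s$ is semisimple if and only if $L$ is. The next lemma is due to Serre \cite[\S10.6]{Ser}.

\begin{lemma}\label{full}
There is a finite \'etale morphism $Y\to S$ without generic sections such that, for every finite $h/k$, the image of $Y(h)$ is the set of points of $S(h)$ which are not full. Full closed points exist. If $S$ is open in $\P^1$, full rational points exist.
\end{lemma}

\begin{proof}
The group $\Gamma$ is a compact $\ell$-adic Lie group, so its Frattini subgroup is open and it has finitely many maximal open subgroups. Every proper closed subgroup lies in one of them. Let $Y$ be the disjoint union of the corresponding connected covers of $S$. Each has degree greater than $1$, and the first assertion follows.

For the others, choose a dominant, generically finite rational map from $S$ to an affine space. If $S\subseteq\P^1$, take a coordinate. By Hilbert's irreducibility theorem, some rational point of the affine space has irreducible fiber, of the generic degree, in $S$ and in each component of $Y$. Its fiber in $S$ is a full closed point.
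\end{proof}

\subsection{Models}

For the rest of this section, $S$ is smooth and geometrically connected over a number field $k$. The following is essentially \cite[Proposition 4.1]{LZ}.

\begin{lemma}\label{spread}
Let $L$ be a $\Ql$-local system on $S$. If $L_s$ is unramified almost everywhere for some closed point $s$, then $L$ extends to a model of $S$.
\end{lemma}

\begin{proof}
By purity of the branch locus, it suffices to show that $L$ is unramified at the generic points of almost all closed fibers of a model. This may be checked on a connected finite \'etale cover of $S$, since the cover spreads out. We may thus assume, after enlarging $k$, that the monodromy representation $\rho$ has pro-$\ell$ image and that $s$ is rational.

Choose a smooth compactification of $S$ with normal crossings boundary. For $N$ sufficiently divisible, it extends to such a compactification of a model $\mc S$ over $\mc O_k[1/N]$, the point $s$ extends to a section, and $L_s$ is unramified outside $N$. Let $R$ be the strict henselization at a prime not dividing $N$, and $F$ its fraction field. The map $\pi_1(S_{\bar k})\to\pi_1(\mc S_R)$ is an isomorphism on maximal pro-$\ell$ quotients \cite[Expos\'e XIII]{SGA1}. Hence $\rho|_{\pi_1(S_{\bar k})}$ comes from a representation $\rho'$ of $\pi_1(\mc S_R)$.

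Now $\pi_1(S_F)=\pi_1(S_{\bar k})\rtimes s_*G_F$, and both $\rho$ and the pullback of $\rho'$ are trivial on $s_*G_F$. So they agree on $\pi_1(S_F)$, and $L$ extends to $\mc S_R$.
\end{proof}

\begin{lemma}\label{approx}
Let $x_1,\dots,x_m$ be closed points of a model $\mc S$. There are a number field $F$, a point $s\in S(F)$ and places $v_1,\dots,v_m$ of $F$ such that $s$ reduces to $x_i$ at $v_i$, and $v_i$ has residue field $k(x_i)$.
\end{lemma}

\begin{proof}
Choose functions on an affine neighbourhood of all the $x_i$ whose differentials form a basis of the relative differentials at each $x_i$. They define an \'etale map $t\colon U\to\A^d$ over $\mc O_k[1/N]$, where $U$ is open and contains the $x_i$.

By weak approximation there is a finite extension $F_0/k$ with distinct places $w_i$, lying over the primes below the $x_i$, with residue fields $k(x_i)$. By smoothness, lift $x_i$ to $y_i\in U(\mc O_{w_i})$, where $\mc O_{w_i}$ is the completed local ring. Hilbert's irreducibility theorem is compatible with weak approximation \cite{Eke}. So we can choose $a\in\A^d(F_0)$, close to $t(y_i)$ at each $w_i$, such that $t^{-1}(a)=\spec F$ for a field $F$. By Hensel's lemma, $a$ lifts to a point of $U(\mc O_{w_i})$ reducing to $x_i$. This lift is an embedding of $F$ in the completion of $F_0$ at $w_i$, and it defines $v_i$.
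\end{proof}

\section{Companions}

\subsection{Constituents of Tate modules}

Let $B$ be a simple abelian variety over a number field $F$. Let $Z_B$ be the center of the division algebra $\End^0B$, and write $[\End^0B:Z_B]=m_B^2$. The algebra $\End^0B\otimes\Ql$ is a product of matrix algebras indexed by the embeddings of $Z_B$, which gives a decomposition
\begin{equation}\label{decomp}
V_\ell B\otimes\Ql=\bigoplus_{\tau\colon Z_B\to\Ql}W_{B,\tau}^{\oplus m_B}.
\end{equation}
We use this notation for every prime $\ell$.

\begin{lemma}\label{const}
Let $v$ be a finite place of $F$.
\begin{enumerate}
\item The $W_{B,\tau}$ are irreducible. They are pairwise non-isomorphic as $\tau$ and the isogeny class of $B$ vary. Moreover, $m_B$ divides $\dim W_{B,\tau}$.
\item If $v\nmid\ell$ and one $W_{B,\tau}$ is unramified at $v$, then $B$ has good reduction at $v$.
\item If $B$ has good reduction at $v$, there is $P_{B,v}\in Z_B[T]$ such that Frobenius at $v$ has characteristic polynomial $\tau(P_{B,v})$ on $W_{B,\tau}$, for all $\ell$ prime to $v$ and all $\tau$.
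\end{enumerate}
\end{lemma}

\begin{proof}
The first two claims of (1) follow from Faltings' theorem. If $H_1(B(\mathbb C),\Q)$ has dimension $a$ over $\End^0B$, then $\dim W_{B,\tau}=am_B$.

For (2), the inertia invariants of $V_\ell B$ form the rational Tate module of the identity component of the special fiber of the N\'eron model \cite[\S1]{SeT}. Elements of $Z_B$ act on it with rational characteristic polynomials, so it is a free $Z_B\otimes\Q_\ell$-module. The same holds for $V_\ell B$. By hypothesis the two modules have the same $\tau$-component, hence the same rank, and so they are equal. Apply the criterion of N\'eron--Ogg--Shafarevich.

For (3), the characteristic polynomial of Frobenius on the free $Z_B\otimes\Q_\ell$-module $V_\ell B$ lies in $Z_B[T]$ and is independent of $\ell$ \cite[Chapter II]{Rib}. By \eqref{decomp} it is an $m_B$-th power over an algebraic closure. Its monic $m_B$-th root is unique, so this root lies in $Z_B[T]$.
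\end{proof}

Thus the representations of abelian origin are exactly the direct sums of representations $W_{B,\tau}$. Such a representation stays of abelian origin over a finite extension of $F$, and its size does not increase.

\subsection{Gluing}

Let $\mc X$ be a regular scheme of finite type over $\Z[1/\ell]$. Suppose that each closed point $x$ is assigned a monic polynomial $Q_x$ of degree $r$, with coefficients in a fixed finite extension of $\Q_\ell$ and with $\ell$-adic units as roots. Such an assignment can be pulled back along a morphism of finite type, by raising the roots to the degrees of the residue extensions. We say that it is \emph{realized} by a local system if the $Q_x$ are its Frobenius polynomials. By a \emph{regular curve} we mean a connected regular scheme of dimension one and of finite type over $\Z$.

\begin{theorem}[{Drinfeld \cite[Theorem 2.5 and Lemma 2.7]{Dri}}]\label{glue}
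The assignment is realized by a $\Ql$-local system on $\mc X$ provided that
\begin{enumerate}
\item its pullback to every regular curve is realized by a $\Ql$-local system;
\item there is a dominant \'etale morphism $\mc X'\to\mc X$ such that its pullback to every smooth separated curve over a finite field mapping to $\mc X'$ is realized by a tame $\Ql$-local system.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{comp}
Let $S$ be smooth and geometrically connected over a number field, and $L$ a $\Ql$-local system on a model $\mc S$. Suppose that $L_s^{\sesi}$ is of abelian origin for every closed point $s\in S$. Let $P_x$ be the Frobenius polynomials of $L$, and $E\subseteq\Ql$ the field generated by their coefficients.
\begin{enumerate}
\item If every $L_s^{\sesi}$ has size at most $g$, then $[E:\Q]\le(2g)!$.
\item If $E$ is a number field, then for each $\sigma\colon E\to\Ql$ there is a semisimple local system $L^\sigma$ on $\mc S$ with Frobenius polynomials $\sigma(P_x)$. Moreover, $(L^\sigma_s)^{\sesi}$ is a sum of representations $W_{B,\tau}$, where only those $B$ occur which occur in $L_s^{\sesi}$.
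\end{enumerate}
\end{proposition}

\begin{proof}
Let $F$ be a number field and $s\in S(F)$. Write
\[L_s^{\sesi}=\bigoplus_{j}W_{B_j,\tau_j}.\]
Let $v$ be a place at which $s$ extends to an integral point of $\mc S$. Then $L_s$ is unramified at $v$. By Lemma \ref{const}, every $B_j$ has good reduction at $v$, and the characteristic polynomial of Frobenius on $L_s$ is
\begin{equation}\label{poly}
\prod_j\tau_j(P_{B_j,v}).
\end{equation}
By Lemma \ref{approx}, every $P_x$ has this form. In particular, its roots are algebraic integers, and units away from the characteristic of $k(x)$.

(1) Given finitely many closed points $x_i$, choose $s$ as in Lemma \ref{approx}. The $B_j$ are isogeny factors of one abelian variety of dimension at most $g$. So the sum of the degrees $[Z_B:\Q]$ over their distinct isogeny classes is at most $2g$. By \eqref{poly}, the coefficients of all the $P_{x_i}$ lie in the splitting field of an \'etale $\Q$-algebra of degree at most $2g$. Every finitely generated subfield of $E$ therefore has degree at most $(2g)!$, and so does $E$.

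(2) Extend $\sigma$ to an automorphism of the algebraic closure $\Qb$ of $\Q$ in $\Ql$. We check the hypotheses of Theorem \ref{glue} for $Q_x=\sigma(P_x)$. Let $C\to\mc S$ be a morphism from a regular curve.

Suppose first that the function field $F$ of $C$ is a number field, and let $s\in S(F)$ be the generic point of $C$. The $B_j$ have good reduction at every closed point of $C$, so
\begin{equation}\label{conj}
\bigoplus_jW_{B_j,\sigma\tau_j}
\end{equation}
is a local system on $C$. Its Frobenius polynomials are obtained by applying $\sigma$ to \eqref{poly}, as required.

If $C$ lies over a finite field, the required companion of $L|_C$ exists by Lafforgue's theorem \cite[Th\'eor\`eme VII.6]{Laf}; see also \cite[Theorem 1.1]{Dri}. Let $\mc S'\to\mc S$ be a finite \'etale cover on which $L$ has pro-$\ell$ monodromy. If $C$ maps to $\mc S'$, then $L|_C$ is tame. Its semisimple companions are tame as well, by Deligne's theorem on the compatibility of local monodromy \cite[Th\'eor\`eme 9.8]{Del}.

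Theorem \ref{glue} now gives a local system on $\mc S$, and we let $L^\sigma$ be its semisimplification. By Chebotarev's theorem, $(L^\sigma_s)^{\sesi}$ is the representation \eqref{conj}.
\end{proof}

\section{Twisted moduli spaces}

\subsection{Hilbert irreducibility}

Following \cite{BreA}, we call a scheme of finite type over a field \emph{geometrically mordellic} if, over an algebraic closure, all its integral subvarieties are of general type. Finite schemes are allowed. Under the weak Bombieri--Lang conjecture, such a scheme over a finitely generated field has finitely many rational points: apply the conjecture to the components of their Zariski closure.

\begin{theorem}[{Bresciani \cite[Theorems A and B]{BreA}}]\label{hit}
Assume the weak Bombieri--Lang conjecture. Let $C$ be a smooth, geometrically connected curve over a field $k$ finitely generated over $\Q$, and $X\to C$ a morphism of finite type with geometrically mordellic fibers. Suppose that one of the following holds:
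\begin{itemize}
\item $X(h)\to C(h)$ is onto for all finite extensions $h/k$;
\item $C$ is open in $\P^1$ and $X(k)\to C(k)$ is onto.
\end{itemize}
Then $X\to C$ has a section over $k(C)$.
\end{theorem}

We will apply it using the following result.

\begin{theorem}[Brunebarbe \cite{Bru}]\label{gentype}
For each $d$ and all sufficiently large $N$, every subvariety of the complex moduli space $\mc A_d(N)$ of principally polarized abelian varieties of dimension $d$ with symplectic level $N$ structure is of general type.
\end{theorem}

Let $\Theta$ be a lisse $\Z_\ell$-sheaf on $C$, free of rank $2d$. For $\ell^n\ge3$, let $X_n(\Theta)$ classify, over a $C$-scheme, the principally polarized abelian schemes $B$ together with an isomorphism
\[\varphi\colon\Theta/\ell^n\Theta\xrightarrow{\ \sim\ }B[\ell^n].\]
We fix no pairing on $\Theta$, and impose no condition on $\varphi$.

\begin{lemma}\label{moduli}
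The functor $X_n(\Theta)$ is represented by a quasi-projective $C$-scheme. For large $n$, its fibers are geometrically mordellic.
\end{lemma}

\begin{proof}
If $\Theta/\ell^n\Theta$ is constant, this is the base change of the fine moduli space with full level structure. In general it is the twist of that space by the $\GL_{2d}(\Z/\ell^n)$-torsor of bases of $\Theta/\ell^n\Theta$. The twist exists by quasi-projectivity.

A geometric fiber is a disjoint union indexed by the pullback of the Weil pairing under $\varphi$. Every perfect alternating pairing on $(\Z/\ell^n)^{2d}$ has a symplectic basis, so each piece is a copy of $\mc A_d(\ell^n)$. Apply Theorem \ref{gentype}.
\end{proof}

\subsection{Local systems on curves}

\begin{proposition}\label{curve}
Assume the weak Bombieri--Lang conjecture. Let $C$ be a smooth, geometrically connected curve over a field $k$ finitely generated over $\Q$, with function field $K$. Let $V$ be a semisimple $\Q_\ell$-local system on $C$. Suppose that $V_c^{\sesi}$ is a Tate module for every closed point $c$, or that $C$ is open in $\P^1$ and this holds for every $c\in C(k)$. Then $V_K$ is a Tate module.
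\end{proposition}

\begin{proof}
Call a point of $C$ \emph{tested} if it lies in $C(h)$ for some finite $h/k$ in the first case, or in $C(k)$ in the second. Then $V_c^{\sesi}$ is a Tate module at every tested point. Choose a $\Z_\ell$-lattice $\Lambda\subset V$ stable under $\pi_1(C)$, and put
\[\Theta=\bigl(\Lambda\oplus\Lambda^\vee(1)\bigr)^{\oplus4}.\]
Let $\Gamma$ be the monodromy group of $\Theta$, and $Y\to C$ the cover given by Lemma \ref{full} for $\Theta\otimes\Q_\ell$. Note that $V$ is a representation of $\Gamma$.

\emph{Step 1: points on the twisted moduli spaces.} Let $c\in C(h)$ be a full tested point. Then $V_c$ is semisimple, so $V_c\simeq V_\ell A_c$ for an abelian variety $A_c$ over $h$. Every stable lattice in $V_\ell A_c$ is the integral Tate module of an isogenous abelian variety, so we may assume that $T_\ell A_c\simeq\Lambda_c$. By Zarhin's trick \cite{Zar}, $(A_c\times A_c^\vee)^4$ has a principal polarization over $h$. Its integral Tate module is $\Theta_c$. Hence $c$ lifts to $X_n(\Theta)(h)$ for every $n$ with $\ell^n\ge3$.

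\emph{Step 2: an abelian variety over $K$.} The tested points which are not full lift to $Y$. So every tested point lifts to $X_n(\Theta)\sqcup Y$. For large $n$, this scheme has a generic section by Lemma \ref{moduli} and Theorem \ref{hit}. Since $Y$ has none, the set $\Sigma_n$ of generic sections of $X_n(\Theta)$ is non-empty. It is also finite, because the generic fiber is geometrically mordellic over the finitely generated field $K$.

Reducing the level gives maps $\Sigma_{n+1}\to\Sigma_n$, and an inverse limit of non-empty finite sets is non-empty. An element of the limit is an abelian variety $B$ over $K$ with compatible isomorphisms $\Theta_K/\ell^n\Theta_K\simeq B[\ell^n]$. Thus
\[T_\ell B\simeq\Theta_K.\]
By the criterion of N\'eron--Ogg--Shafarevich, $B$ extends to an abelian scheme over $C$.

\emph{Step 3: cutting out $V$.} So far $V_K$ is only the image of an $\ell$-adic projector on $V_\ell B$, and we need a rational one. Fix a full tested point $c$, which exists by Lemma \ref{full}. By Faltings' theorem, the specialization map
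\[\End^0B\longrightarrow\End^0B_c\]
becomes the identity of $\End_\Gamma(\Theta\otimes\Q_\ell)$ after tensoring with $\Q_\ell$. It is therefore an isomorphism.

Again by Faltings' theorem, $B_c$ is isogenous to $(A_c\times A_c^\vee)^4$. So some idempotent of $\End^0B_c$ cuts out an abelian variety isogenous to $A_c$. Lift it to an idempotent $e\in\End^0B$, and let $A$ be the image of a non-zero integral multiple of $e$. The representations $V_\ell A=e(\Theta\otimes\Q_\ell)$ and $V$ both factor through $\Gamma$, and their fibers at $c$ are both isomorphic to $V_\ell A_c$. Since $c$ is full, they are isomorphic.
\end{proof}

\section{Proofs of the main theorems}

\begin{TA}
Assume the weak Bombieri--Lang conjecture. Let $S$ be a normal, geometrically connected variety over a field $k$ finitely generated over $\Q$, and $L$ a semisimple $\Q_\ell$-local system on $S$. If $L_s^{\sesi}$ is a Tate module for every closed point $s$, then $L$ is a Tate module.

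If $S$ is open in $\P^1$, the hypothesis is only needed for $s\in S(k)$.
\end{TA}

\begin{proof}
We show that $L_\eta^{\sesi}$ is a Tate module for every scheme-theoretic point $\eta\in S$, by induction on the transcendence degree $d$ of $K=k(\eta)$ over $k$. The case $d=0$ is the hypothesis.

Suppose that $d>0$. Choose an intermediate field $k'$, algebraically closed in $K$, over which $K$ has transcendence degree one. The morphism $\spec K\to S$ extends to a morphism $C\to S$, where $C$ is a smooth, geometrically connected curve over $k'$ with function field $K$. Let $V$ be the semisimplification of the pullback of $L$ to $C$.

A closed point $c\in C$ maps to a point $\xi\in S$ whose residue field embeds in $k'(c)$, and so has transcendence degree less than $d$. By induction, $L_\xi^{\sesi}$ is a Tate module. Its pullback to $k'(c)$ is again a Tate module, hence semisimple, so it equals $V_c^{\sesi}$. By Proposition \ref{curve}, $V_K$ is a Tate module. As $G_K\to\pi_1(C)$ is surjective, $V_K=L_\eta^{\sesi}$. This completes the induction.

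Now let $\eta$ be the generic point of $S$. Since $S$ is normal, $G_{k(S)}\to\pi_1(S)$ is surjective, and $L_\eta$ is semisimple. Hence $L_\eta\simeq V_\ell A$ for an abelian variety $A$ over $k(S)$. If $S$ is open in $\P^1$, Proposition \ref{curve} gives this directly from the hypothesis at rational points.

By a theorem of Grothendieck \cite[\S4]{Gro}, an abelian variety over the function field of a normal variety of characteristic $0$ extends to an abelian scheme if its Tate module extends to a local system. So $A$ extends to $S$, and the extension has Tate module $L$.
\end{proof}

\begin{TB}
Let $S$ be a smooth, geometrically connected variety over a number field, and $L$ a semisimple $\Ql$-local system on $S$ such that $L_s^{\sesi}$ is of abelian origin for every closed point $s$. Then $L$ extends to a model of $S$, and the following are equivalent.
\begin{enumerate}
\item The sizes of the $L_s^{\sesi}$ are bounded.
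\item The coefficients of the Frobenius polynomials generate a number field.
\item $L$ is a direct summand of $M\otimes\Ql$, where $M$ is a semisimple $\Q_\ell$-local system such that $M_s^{\sesi}$ is a Tate module for every closed point $s$.
\end{enumerate}
\end{TB}

\begin{proof}
At a full closed point $s$ we have $L_s=L_s^{\sesi}$. This representation is of abelian origin, so it is unramified almost everywhere. By Lemma \ref{spread}, $L$ extends to a model $\mc S$.

Proposition \ref{comp} shows that (1) implies (2). If (3) holds, the sizes are at most half the rank of $M$, which gives (1).

Assume (2). Let $E$ be the coefficient field and $r$ the rank of $L$. With the notation of Proposition \ref{comp}, put
\[M_0=\bigoplus_{\sigma\colon E\to\Ql}L^\sigma.\]
This local system is semisimple and has rational Frobenius polynomials. By Chebotarev's theorem on $\mc S$, the summand indexed by the inclusion of $E$ is $L$.

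The local system $M_0$ is defined over a finite extension of $\Q_\ell$, say of degree $e$. Let $M_1$ be the semisimple $\Q_\ell$-local system obtained by restriction of scalars. Since the Frobenius polynomials of $M_0$ are rational, $M_1\otimes\Ql$ and $M_0^{\oplus e}$ have the same Frobenius polynomials, and are therefore isomorphic. We claim that $M=M_1^{\oplus r!}$ satisfies (3).

Fix a closed point $s$. By Proposition \ref{comp},
\[(M_0)_s^{\sesi}=\bigoplus_{B,\tau}W_{B,\tau}^{\oplus n(B,\tau)},\]
where $B$ runs over the isogeny classes occurring in $L_s^{\sesi}$. Let $\gamma\in\operatorname{Gal}(\Qb/\Q)$. By Lemma \ref{const}(3), replacing each $W_{B,\tau}$ with $W_{B,\gamma\tau}$ applies $\gamma$ to the Frobenius polynomials, and so leaves them unchanged. Chebotarev's theorem and Lemma \ref{const}(1) give $n(B,\gamma\tau)=n(B,\tau)$. Since $Z_B$ is a field, $n(B,\tau)=n(B)$ is independent of $\tau$.

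For each $B$, some $W_{B,\tau}$ is a summand of $L_s^{\sesi}$. Lemma \ref{const}(1) then gives $m_B\le r$, so $m_B$ divides $r!$. By \eqref{decomp}, the Tate module of
\[\prod_BB^{\,e\,r!\,n(B)/m_B}\]
has the same character as $M_s^{\sesi}$. Both are semisimple $\Q_\ell$-representations, so they are isomorphic.
\end{proof}

\begin{proof}[Proof of Corollary A]
The condition is clearly necessary. Conversely, suppose that it holds for $L$. The fiber at a full closed point is semisimple, so $L$ is semisimple. By Theorem B, $L$ is a direct summand of $M\otimes\Ql$ with $M$ as in (3). By Theorem A, $M$ is a Tate module.
\end{proof}

\begin{proof}[Proof of Corollary B]
Let $k$ be the base field and $u$ a place above $\ell$. The variety $S_{k_u}$ is geometrically connected, and it has a closed point at which $L$ is de Rham with Hodge--Tate weights in $\{0,1\}$. Apply the rigidity theorem of Liu and Zhu \cite[\S1]{LZ} to a restriction of scalars of $L$ to $\Q_\ell$. It shows that every closed fiber over $S_{k_u}$ is de Rham with the same weights.

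Each closed point $t\in S$ extends to an integral point of the model at almost all places of $k(t)$. So $L_t$ is unramified almost everywhere, and its Frobenius eigenvalues have the required absolute values. All these properties pass to $L_t^{\sesi}$, which is therefore of abelian origin by the Fontaine--Mazur conjecture in weight one.

Condition (2) of Theorem B holds by hypothesis. Hence $L|_S$ is a direct summand of $M\otimes\Ql$ with $M$ as in (3), and $M$ is a Tate module by Theorem A.
\end{proof}

\end{document}
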